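\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{Computing Thin Position of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thin position is a basic tool in knot theory, but there has been no general method for finding it. The difficulty is that a given sequence of minima and maxima is shared by infinitely many diagrams. We give an algorithm that decides whether a knot has a Morse position with a prescribed sequence of minima and maxima. As applications, we show that the Gabai width, the trunk and the bridge number of every knot are computable. The main step resembles an idea from the theory of crushing. By discarding the parallel cells of an almost normal surface, we show that every strongly irreducible meridional sphere becomes incompressible once a set of controlled complexity is drilled out of the knot exterior.
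\end{abstract}

\section{Introduction}\label{sec:intro}

Thin position was introduced by Gabai~\cite{Gabai} in his proof of Property~R. It went on to play a central role in the knot complement problem~\cite{GL} and in the recognition of the $3$-sphere~\cite{Th94}.

A knot in $S^3$ is in \textbf{Morse position} if the standard height function restricts to a Morse function on it, with distinct critical values. Reading upwards, and writing $\cup$ for each minimum and $\cap$ for each maximum, gives the \textbf{word} of the position. The word determines the number $n_i$ of points in which the knot meets a level sphere just above the $i$th critical point. Minimising $\sum_i n_i$ over all Morse positions of a knot $K$ gives its \textbf{width}, and a position that attains the minimum is \textbf{thin}. Minimising $\max_i n_i$ gives the \textbf{trunk}~\cite{Ozawa}, and minimising the number of maxima gives the \textbf{bridge number}.

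The obstacle to computing these invariants is that the strands may braid arbitrarily between consecutive critical points, so a word does not determine a finite search. The closest earlier results are the following:
\begin{itemize}
\item Coward~\cite{Coward} gave an algorithm for the bridge number of a hyperbolic knot. Wilson~\cite{Wilson} studied almost normal bridge surfaces in general knot exteriors.
\item Thompson~\cite{Th97} showed that thin position is bridge position when the exterior has no essential meridional planar surface. Together with Coward's algorithm, this gives the width of hyperbolic knots with that property.
\item Heath and Kobayashi~\cite{HK97,HK05} gave a search method for thin position. It takes as input the essential tangle decompositions of the knot and minimal bridge presentations of certain associated graphs.
\item Lee~\cite{Lee} gave a diagrammatic description of width, which yields efficient upper bounds.
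\end{itemize}
To the best of our knowledge, no algorithm was known for the width or trunk of an arbitrary knot, or even of an arbitrary hyperbolic knot. One cannot simply pass to prime summands either, since width is not additive~\cite{BT}. We prove the following results in Section~\ref{sec:words}.

\begin{theorem}\label{thm:word}
There is an algorithm which, given a diagram of a knot $K$ and a word $w$, decides whether $K$ has a Morse position with word $w$.
\end{theorem}

\begin{theorem}\label{thm:invariants}
There are algorithms which compute the width, the trunk and the bridge number of any knot, and which construct Morse positions realising them.
\end{theorem}

Both theorems rest on a finiteness statement. Call a connected meridional planar surface in the knot exterior a \emph{level} (see Section~\ref{sec:prelims} for the precise definitions).

\begin{theorem}\label{thm:finite}
Given a non-trivial knot with exterior $E$, and an integer $m$, one can compute an integer $N$ with the following property. Let $S\subset E$ be either:
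\begin{enumerate}[(a),nosep]
\item a union of at most $m$ disjoint incompressible levels, each with at most $m$ punctures; or
\item a strongly irreducible level with at most $m$ punctures.
\end{enumerate}
Then $E$ has a triangulation with at most $N$ tetrahedra in which $S$ is a subcomplex.
\end{theorem}

In particular, there are only finitely many such surfaces up to homeomorphism of $E$. We make no assumption about essential tori or annuli.

Our approach to part~(b) has an analogue in the work of Burton, de Paiva, He and Hui on crushing surfaces of positive genus~\cite{BdPHH}. However large a normal surface is, it leaves only a few non-parallel cells in each tetrahedron. Those authors show, under suitable hypotheses, that the parallel cells can be flattened without losing any topology. Their one difficult case is a boundary-parallel annulus running through the parallel cells, and they remove it by pushing the surface across the annulus.

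We cannot quote their theorem, because it needs incompressible boundary and our surfaces compress on both sides. Our argument nevertheless has a similar shape. In Section~\ref{sec:strong} we push the surface across the boundary-parallel annuli and discard the parallel cells. The small part of the surface that remains meets every compressing disc, so the surface is incompressible in the complement of two copies of that part. This reduces part~(b) to a bound for incompressible surfaces, which we prove in Section~\ref{sec:incompressible}.

Several other ingredients have precedents. The bundle formed by the parallel cells is used in~\cite{Lackenby,Schleimer}. Simplifying a normal surface by untangling curves on a surface appears in~\cite{MSTW}. The decompositions in Section~\ref{sec:words} are versions of those in~\cite{HS,HK97,ST,TT}. Finiteness theorems and algorithms for closed Heegaard surfaces are due to Johannson~\cite{Johannson} and Li~\cite{Li}.

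Our algorithms call the homeomorphism algorithm for Haken manifolds, and we claim no bound on their running time.

\section{Preliminaries}\label{sec:prelims}

This section fixes terminology and states the results that we quote.

Unless we say otherwise, $K$ is a non-trivial knot and $E$ is its exterior. Thus $E$ is irreducible and $\partial E$ is incompressible. We fix a triangulation $\cT$ of $E$ whose boundary has one vertex and has the meridian as an edge. Such a triangulation can be constructed from a diagram~\cite{JS}. A quantity is \textbf{controlled} if it is at most a computable function of $\cT$ and $m$. A pair $(E,S)$ is \textbf{controlled} if $E$ has a triangulation, with a controlled number of tetrahedra, in which $S$ is a subcomplex.

\subsection{Levels and compression bodies}

A \textbf{level} is a connected planar surface, properly embedded in $E$, whose boundary is a non-empty union of meridians. We call these meridians its \textbf{punctures}. A level caps off to a sphere in $S^3$, so it separates $E$ and has an even number of punctures. A simple closed curve in a level is \textbf{essential} if it does not bound a disc in the level. Compressing a level produces two levels, and a level with two punctures is incompressible.

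Let $V_1$ and $V_2$ be the two sides of a level $H$. A \textbf{$V_i$-curve} is an essential curve in $H$ that bounds a disc in $V_i$. By Dehn's lemma, it is enough for the curve to be null-homotopic in $V_i$. We call $H$ \textbf{strongly irreducible} if curves of both kinds exist, and every $V_1$-curve meets every $V_2$-curve. Such a level is also \textbf{$\partial$-strongly irreducible} if every compressing or $\partial$-compressing disc in $V_1$ meets every such disc in $V_2$.

\begin{observation}\label{obs:bdry}
Let $H$ be a level with at least four punctures, and let $\Delta$ be a $\partial$-compressing disc with $\alpha=\Delta\cap H$. Then $H$ has a compressing disc on the same side, whose boundary lies in a small neighbourhood of the union of $\alpha$ and the punctures that $\alpha$ meets.
\end{observation}

To see this, note that the arc $\Delta\cap\partial E$ lies in an annulus of $\partial E$ between two punctures. If the arc is inessential there, push it off $\partial E$. Otherwise, take the frontier of a neighbourhood of the union of $\Delta$ and this annulus.

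A \textbf{compression body} $C$ is the region swept out by thickening a level $\partial_+C$ and then compressing it repeatedly to one side. The resulting union of levels is denoted $\partial_-C$. We call $C$ \textbf{trivial} if there are no compressions. We use two standard facts:
\begin{itemize}
\item Cutting a compression body along a compressing disc for $\partial_+C$ gives two compression bodies.
\item Suppose two non-trivial compression bodies are glued along $\partial_+$, and have no pair of disjoint compressing discs on opposite sides. Then both surfaces $\partial_-$ are incompressible in the union~\cite[Lemma~1.1]{CG}.
\end{itemize}

\subsection{Normal surfaces and parallel cells}\label{subsec:normal}

The \textbf{weight} of a surface in a triangulated $3$-manifold $X$ is the number of points in which it meets the $1$-skeleton. A surface is \textbf{almost normal} if it is normal apart from one piece, which is either an octagon or two normal discs joined by an unknotted tube.

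It is convenient to thicken each simplex of $X$ to a handle. A normal or almost normal surface $F$ meets the handles in \textbf{tiles}, and cuts them into \textbf{cells}. Three tiles meet at each interior corner, so any union of tiles is a subsurface. A cell is \textbf{parallel} if it lies between two parallel tiles, in the handle of a simplex that is not contained in $\partial X$.

The parallel cells form an $I$-bundle $\cB$ in $X$ cut along $F$, called the \textbf{parallelity bundle}. It is disjoint from $\partial X$, its horizontal boundary lies in $F$, and its vertical boundary consists of annuli when $X$ is orientable. We choose the fibres so that the edges and faces of $X$ meet $\cB$ in unions of fibres.

Each interior handle contains only a constant number of non-parallel cells. The cells in the other handles are counted by the weight of $\partial F$. This gives the following form of the count in~\cite[Section~2.3]{BdPHH}.

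\begin{observation}\label{obs:count}
The number of non-parallel cells, and the total number of their faces, are bounded by a polynomial in the number of tetrahedra and the weight of $\partial F$. The same holds for the number of vertical boundary annuli of $\cB$.
\end{observation}

\subsection{Results that we quote}

Let $X$ be a triangulated compact orientable irreducible $3$-manifold. A system of \textbf{bands} is a subcomplex $\cA\subset\partial X$ consisting of disjoint incompressible annuli, such that every edge of $\cA$ outside $\partial\cA$ joins the two boundary curves of its annulus. Any system of disjoint incompressible annuli that forms a subcomplex of $\partial X$ can be turned into bands, at a computable cost, by attaching a triangulated collar.

A surface is \textbf{clean} if its boundary lies in the interior of $\cA$. The boundary of a clean normal surface consists of normal copies of the cores of the bands. Hence the number of boundary curves is additive under normal sum.

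The first result is the theorem of Jaco and Oertel~\cite{JO}, in Matveev's form~\cite[Proposition~3.3.24, Theorem~4.1.36 and Corollary~4.1.37]{Matveev}. The boundary pattern consists of all edges of $\partial X$ that do not cross a band.

\begin{theorem}\label{thm:JO}
Let $F$ be a connected clean incompressible surface, other than a sphere or disc, with no $\partial$-compressing disc whose arc in $\partial X$ lies in $\cA$. Suppose $F$ has least weight under isotopies through clean surfaces. Then $F$ may be taken to be normal. Moreover, every normal summand of $F$ is incompressible, and is not a sphere, projective plane or disc.
\end{theorem}

If $X$ has $n$ tetrahedra, then every normal surface is a sum of fundamental surfaces with coordinates at most $n2^{7n+2}$~\cite[Lemma~6.1]{HLP}. In particular, there are $2^{O(n^2)}$ fundamental surfaces.

\begin{theorem}[Bachman, Derby-Talbot and Sedgwick~\cite{BDS}]\label{thm:almost}
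A level that is strongly irreducible and $\partial$-strongly irreducible is isotopic to an almost normal surface with respect to $\cT$.
\end{theorem}

\begin{theorem}[Geelen, Huynh and Richter~{\cite[Theorem~1.3]{GHR}}]\label{thm:GHR}
Let $\Sigma$ be a compact surface, possibly non-orientable. Let $\alpha$ and $\gamma$ be systems of $p$ and $s$ disjoint properly embedded arcs, with no common endpoints, such that $\Sigma-\gamma$ is connected. Then some homeomorphism $\varphi$ of $\Sigma$, fixing $\partial\Sigma$ pointwise, satisfies $|\varphi(\alpha)\cap\gamma|\leqslant p(3^s-1)$.
\end{theorem}

Finally, we use the classical algorithms in~\cite[Chapters~4 and~6]{Matveev}. One can test a manifold for irreducibility. One can decide whether a surface compresses to a given side, and find a compressing disc if it does. One can also decide whether two Haken manifolds with boundary pattern are homeomorphic. We apply this last algorithm to irreducible manifolds whose boundaries are divided into labelled incompressible subsurfaces, with the pattern recording the division and the labels.

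\section{Incompressible levels}\label{sec:incompressible}

The goal of this section is the following bound, from which Theorem~\ref{thm:finite}(a) follows by induction.

\begin{proposition}\label{prop:weight}
Let $X\subset E$ be a compact irreducible $3$-manifold, triangulated with $n$ tetrahedra and equipped with bands $\cA\subset\partial E$ whose cores are meridians. Let $F$ be a level with at most $m$ punctures that is clean and incompressible in $X$. Suppose $F$ is not an annulus parallel into $\cA$. Then some homeomorphism of $X$, fixing $\partial X-\cA$ pointwise, takes $F$ to a normal surface of weight at most $2^{\operatorname{poly}(n,m)}$.
\end{proposition}

Throughout this section, we replace $F$ by an image of least weight under such homeomorphisms. The argument for Observation~\ref{obs:bdry} shows that $F$ has no $\partial$-compressing disc meeting $\partial X$ in $\cA$: such a disc would either give a compression or show that $F$ is an annulus parallel into $\cA$. So Theorem~\ref{thm:JO} applies, and we take $F$ to be normal.

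\subsection{Avoiding tall stacks}

A \textbf{stack} of height $k$ is an embedded annulus $Q=S^1\times[1,k]$ in $X$ such that:
\begin{itemize}[nosep]
\item $Q$ meets $F$ precisely in the curves $c_i=S^1\times\{i\}$, for $i=1,\ldots,k$;
\item each annulus $S^1\times[i,i+1]$ is a union of fibres of $\cB$;
\item the core of $Q$ is non-trivial in $\pi_1(X)$; and
\item $Q$ meets the $1$-skeleton in a single arc $\{x\}\times[1,k]$.
\end{itemize}

\begin{lemma}\label{lem:stack}
Let $\beta$ be the number of vertical boundary annuli of $\cB$, and put $r=5\beta+6$ and $\Lambda=3^r r$. Then every stack has height at most $\Lambda^{r+1}$.
\end{lemma}

\begin{proof}
Suppose $Q$ is a stack of height $k>\Lambda^{r+1}$. We construct a homeomorphism, supported in the interior of $X$, that lowers the weight of $F$.

\emph{Step 1: ribbons.} The annulus $Q$ is two-sided. Call the two sides of $c_i$ in $F$ the \textbf{ports} $i^+$ and $i^-$, and call the two sides of each annulus $S^1\times[i,i+1]$ \textbf{gaps}. These annuli project to disjoint two-sided curves in the base $B$ of $\cB$. Cut $B$ along these curves, so that each gap corresponds to a boundary curve of some piece.

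Call a piece \textbf{plain} if it is an annulus bounded by two gaps, and neither $c_1$ nor $c_k$ lies over its interior. Over a plain piece, $\cB$ is a product whose top and bottom are annulus components of $F$ cut along $Q$.

We count the gaps that do not lie on plain pieces. Since $F$ is planar, each component of $B$ is a planar surface or a punctured projective plane. No gap bounds a disc, since the core of $Q$ is non-trivial. Hence:
\begin{itemize}[nosep]
\item the pieces of negative Euler characteristic carry at most $3\beta$ gaps in total;
\item at most $\beta$ gaps lie on annuli that contain a component of $\partial B$;
\item at most $\beta$ gaps lie on M\"obius bands; and
\item at most two further annuli, carrying four gaps, lie under $c_1$ or $c_k$.
\end{itemize}
Breaking the sequences $1^+,\ldots,k^+$ and $1^-,\ldots,k^-$ at these gaps therefore leaves at most $r$ \textbf{intervals} of ports.

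Let $J$ be an interval with at least two ports. The products over its plain pieces assemble into a \textbf{ribbon}, of the form $(\text{annulus})\times I$, which joins $J$ to an interval $J'$ of the same size. We have $J'\neq J$. Otherwise the ribbon would induce an isometric involution of $J$, and this would fix a port or a gap. That is impossible, because the two boundary curves of an annulus piece are distinct ports or distinct gaps.

\emph{Step 2: a circle bundle.} There are at most $r$ intervals. So we may choose $j\in\{0,\ldots,r\}$ such that no interval has size in $(\Lambda^j,\Lambda^{j+1}]$. Call an interval or ribbon \textbf{wide} if its size exceeds $\Lambda^{j+1}$.

Let $R$ be a regular neighbourhood of the union of $Q$ and the wide ribbons. This is a circle bundle over a surface $\Sigma$, which consists of a disc (coming from $Q$) with one $1$-handle for each wide ribbon. The surface $F\cap R$ is the union of the fibres over a $1$-manifold $\alpha\subset\Sigma$. Since $F$ has no closed components, $\alpha$ consists of arcs. These end at ports in intervals that are not wide, so their number $p$ is at most $r\Lambda^j$.

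The $1$-skeleton meets $R$ in arcs transverse to the fibres. The arc in $Q$ projects to an arc $\gamma_0$ across the disc, and $\alpha$ crosses $\gamma_0$ exactly $k$ times. The other arcs project to cocores of the $1$-handles, and $\alpha$ crosses each of these more than $\Lambda^{j+1}$ times. The weight of any union of fibres is the number of crossings between its projection and all these arcs.

\emph{Step 3: untangling.} Apply Theorem~\ref{thm:GHR} to $\alpha$ and one cocore from each $1$-handle. After an isotopy, $\varphi(\alpha)$ runs straight through the $1$-handles at most $p(3^r-1)$ times in total. It therefore meets the disc in at most $3^rp\leqslant\Lambda^{j+1}$ arcs, and we may arrange that each of them crosses $\gamma_0$ at most once. So $\varphi(\alpha)$ crosses every cocore less often than $\alpha$ does, and it crosses $\gamma_0$ fewer than $k$ times.

Since $R$ is orientable, it is the quotient of $\widetilde\Sigma\times S^1$ by an involution, where $\widetilde\Sigma$ is the orientation cover. The involution acts by the deck transformation on $\widetilde\Sigma$ and by a reflection on $S^1$. Hence $\varphi$ lifts to a fibre-preserving homeomorphism of $R$ that fixes $\partial R$ pointwise. Extending by the identity gives a homeomorphism of $X$ that lowers the weight of $F$, which is a contradiction.
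\end{proof}

\subsection{Bounding the weight}

\begin{lemma}\label{lem:torus}
If $F=F'+kT$, where $T$ is an incompressible normal torus and $k\geqslant2$, then there is a stack of height $k$.
\end{lemma}

\begin{proof}
Form the sum inside a fibred neighbourhood of the branched surface carrying $F$, as in~\cite{FO}, so that only tiles of the same type cross. The set $F'\cap T$ is a union of disjoint curves, so its complement in $T$ contains an essential curve $c$. Take $c$ to miss the edges and to be transverse to the faces.

Place the $k$ copies of $T$ close together. The regular exchanges then take place away from the vertical annulus $Q=c\times[1,k]$, and $Q$ satisfies the first three conditions for a stack.

Since $c$ is non-trivial in $\pi_1(X)$, the annulus $Q$ meets some face. It does so in segments, each crossing $k$ parallel normal arcs. Among the segments that cross arcs of one type, choose one nearest to an edge on which these arcs end. The rectangle of fibres between this segment and the edge has interior disjoint from $Q$. Pushing $Q$ across the rectangle until it reaches the edge gives the fourth condition.
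\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Write $F$ as a sum of fundamental surfaces. By Theorem~\ref{thm:JO}, every summand has non-positive Euler characteristic. Counting with multiplicity, at most $m$ summands have boundary, and at most $m$ have negative Euler characteristic. The others are incompressible tori, since $S^3$ contains no Klein bottle.

By Lemmas~\ref{lem:stack} and~\ref{lem:torus}, each torus has multiplicity at most $\Lambda^{r+1}$. By Observation~\ref{obs:count}, this is $2^{\operatorname{poly}(n,m)}$. The bounds on the number and size of fundamental surfaces complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(a)]
We add the levels one at a time. Suppose $(E,S')$ is controlled, and let $F$ be the next level. Let $X$ be the component of $E$ cut along $S'$ that contains $F$. This manifold is irreducible. For bands, take the annuli $X\cap\partial E$; if $S'$ is empty, take one meridional annulus containing $\partial F$.

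If $F$ is an annulus parallel into a band, then it is determined up to isotopy by that band. Otherwise, apply Proposition~\ref{prop:weight}. The resulting homeomorphism extends over $E$ and fixes $S'$. In both cases, subdividing along the image of $F$ shows that $(E,S'\cup F)$ is controlled.
\end{proof}

\section{Strongly irreducible levels}\label{sec:strong}

In this section we prove Theorem~\ref{thm:finite}(b). Throughout, $H$ is a strongly irreducible level with at most $m$ punctures, and $V_1$ and $V_2$ are its sides. Note that $H$ has at least four punctures, and that $V_1$ and $V_2$ are irreducible.

\subsection{Curves and annuli in the parallel cells}

\begin{lemma}\label{lem:planar}
Let $\cB_1\subset V_1$ be an $I$-bundle whose horizontal boundary lies in the interior of $H$ and whose frontier is its vertical boundary. Let $Y$ be a compact subsurface of the horizontal boundary, and let $\mu$ be a $V_1$-curve in the interior of $Y$. Then one of the pieces $Z$ of $Y$ cut along $\mu$ has the following properties:
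\begin{itemize}[nosep]
\item $\mu$ is a boundary curve of $Z$, and every boundary curve of $Z$ is null-homotopic in $V_1$; and
\item some boundary curve of $Z$ other than $\mu$ is a $V_1$-curve.
\end{itemize}
\end{lemma}

\begin{proof}
Form an abstract $I$-bundle $\widehat\cB_1$ by attaching a copy of $D^2\times I$ to each vertical boundary annulus that is null-homotopic in $V_1$. Take a disc in $V_1$ bounded by $\mu$, transverse to the vertical boundary. Its piece adjacent to $\mu$ is a planar surface in $\cB_1$, whose other boundary curves lie in the vertical boundary and are null-homotopic in $V_1$. So $\mu$ is null-homotopic in $\widehat\cB_1$.

The horizontal boundary of $\widehat\cB_1$ is $\pi_1$-injective, so $\mu$ bounds a disc in it. Removing the attached discs leaves a planar surface $Z_0\subset H$ in which every loop is null-homotopic in $V_1$. Let $Z$ be the piece adjacent to $\mu$ that lies in $Z_0$. If its other boundary curves were all inessential in $H$, then $\mu$ would be inessential too.
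\end{proof}

\begin{lemma}\label{lem:fold}
Let $A\subset V_2$ be a properly embedded annulus with both ends in the interior of $H$. If one end $\mu$ is a $V_1$-curve, then $A$ is parallel through $V_2$ to an annulus in $H$.
\end{lemma}

\begin{proof}
The annulus $A$ is incompressible, since otherwise a parallel copy of $\mu$ would be a $V_2$-curve. In particular, both of its ends are essential in $H$.

Choose a compressing disc $D\subset V_2$ that meets $A$ minimally. The usual surgeries remove circles and inessential arcs of $A$ from the intersection. Since $\partial D$ meets $\mu$, some spanning arcs remain, and one that is outermost in $D$ gives a $\partial$-compression of $A$. The result is a disc in $V_2$ that can be made disjoint from $\mu$.

By strong irreducibility, this disc has inessential boundary, so it cuts off a ball from $V_2$. Undoing the $\partial$-compression turns this ball into the required parallelism.
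\end{proof}

\subsection{Discarding the parallel cells}

The next proposition is the heart of the paper. The annuli that we call folds play the role of the bad bigon paths in~\cite[Section~4.1]{BdPHH}.

\begin{proposition}\label{prop:core}
Suppose $H$ is almost normal. Then, after an isotopy, the interior of $H$ contains a compact subsurface $P$ such that $(E,P)$ is controlled and $H-P$ contains no $V_1$-curve and no $V_2$-curve.
\end{proposition}

\begin{proof}
Each puncture is a normal meridian in a one-vertex torus, so it has weight two. Thus all the quantities in Observation~\ref{obs:count} are controlled. Let $\cB_i$ be the part of the parallelity bundle in $V_i$. Let $Y\subset H$ be the union of the tiles that face parallel cells on both sides.

\emph{Step 1: choosing a side.} If $Y$ contains a $V_1$-curve, then by Lemma~\ref{lem:planar} some component of $\partial Y$ is a $V_1$-curve. Every curve in $Y$ can be pushed off $\partial Y$, so in this case $Y$ contains no $V_2$-curve. After exchanging the sides if necessary, we may therefore assume that \emph{$Y$ contains no $V_2$-curve}.

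Let $\cE\subset\cB_2$ be the union of the parallel cells whose two horizontal faces both lie in $Y$. This is an $I$-bundle, and the rest of $V_2$ consists of a controlled number of cells. Each vertical boundary annulus $A$ of $\cE$ has one of three types:
\begin{itemize}
\item One end of $A$ is inessential in $H$. The other end is then null-homotopic in $V_2$ and lies in $Y$, so it is inessential as well.
\item One end of $A$ is a $V_1$-curve. We call $A$ a \textbf{fold}. By Lemma~\ref{lem:fold}, it cuts off a solid torus $U_A\subset V_2$, across which it is parallel into $H$.
\item Neither end of $A$ is null-homotopic in $V_1$. We call $A$ an \textbf{anchor}.
\end{itemize}

\emph{Step 2: pushing across the folds.} The solid tori $U_A$ have disjoint frontiers and miss $\partial E$, so any two are nested or disjoint. Say that a component $\Phi$ of $\cE$ \textbf{survives} if it lies in none of them. Call a fold in the boundary of a surviving component a \textbf{hole}. The solid torus of a hole is maximal, and lies on the side away from $\Phi$.

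We claim that a surviving component $\Phi$ with a hole also has an anchor. Suppose not, and let $\widetilde\Phi$ be its horizontal boundary. Each component of $\widetilde\Phi$ contains an end of the hole, which is an essential curve. So each inessential boundary curve of $\widetilde\Phi$ bounds a disc of $H$ outside $\widetilde\Phi$. The union of $\widetilde\Phi$, these discs, and the annuli $U_A\cap H$ for the holes $A$ is then a closed surface contained in $H$. This is impossible, since $H$ is connected and has boundary.

Now isotope $H$ across the maximal solid tori $U_A$, which transfers them from $V_2$ to $V_1$. Every hole becomes an annulus in $H$ whose core is a $V_1$-curve.

\emph{Step 3: sliding the holes.} Choose disjoint thickened discs in $V_1$ whose boundary annuli are the holes. Adding them extends each surviving component $\Phi$ to an embedded $I$-bundle $\Phi^+$, whose base has one extra disc for each hole.

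If $\Phi$ has holes, choose a small half-disc $\delta$ in its base, meeting the boundary along an anchor and lying under a single cell. If $\Phi$ has no holes, let $\delta$ be empty. An isotopy of the base of $\Phi^+$, supported in its interior, carries the extra discs to a row of small discs in $\delta$. This lifts to an isotopy of $\Phi^+$, which extends to an ambient isotopy of $E$. Apply it to $H$. The holes are now short vertical tubes in the box over $\delta$.

For each surviving $\Phi$, remove from $H$ the horizontal boundary of $\Phi^+$ over the complement of $\delta$. Let $P$ be the closure of what remains. It consists of faces of cells of $V_2$ that are not in $\cE$, together with the tops and bottoms of the boxes and the tubes joining them. The number of such cells, boxes and tubes is controlled. Cutting the handles along only the tiles that bound these cells and boxes gives a cell structure of controlled size. Hence $(E,P)$ is controlled.

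\emph{Step 4: no compressing curve survives.} Let $\mu$ be a curve in $H-P$, and undo the two isotopies. Then $\mu$ lies in the horizontal boundary $\widetilde\Phi\subset Y$ of a surviving component. By Step~1, it is not a $V_2$-curve. Moreover, using the preimage of $\delta$, each end of each hole of $\Phi$ can be joined to an end of an anchor by a path in $\widetilde\Phi-\mu$.

Suppose $\mu$ is a $V_1$-curve, and apply Lemma~\ref{lem:planar} to $\widetilde\Phi$. The resulting piece $Z$ has a second boundary curve that is a $V_1$-curve, and this must be an end of a hole. So $Z$ also contains an end of an anchor. That curve is not null-homotopic in $V_1$, which contradicts the lemma.

Finally, $P$ contains a collar of $\partial H$. Removing a thinner collar from $P$ preserves both conclusions, since a meridian is not null-homotopic in $E$.
\end{proof}

\subsection{Drilling}

\begin{lemma}\label{lem:drill}
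Let $P$ be as in Proposition~\ref{prop:core}. In a bicollar $H\times[-2,2]$, put $L=P\times([-2,-1]\cup[1,2])$. Then $L$ has a union of components $L'$ such that the manifold $X$ obtained by removing the interior of $L'$ from $E$ is irreducible, and $H$ is incompressible in $X$.
\end{lemma}

\begin{proof}
We first show that $H$ is incompressible in $E-L$. Suppose $D$ is a compressing disc on the side $V_1$, which we take to contain $H\times[0,2]$.

Discard the components of $P$ that lie in discs of $H$, and then add the complementary components that are discs. This gives a subsurface $\widehat P$ with essential boundary. The complement $H-\widehat P$ still contains no $V_1$-curve, since a curve can be isotoped off disjoint discs. For each added disc $\Delta$, the disc $\Delta\times\{3/2\}$ has its boundary on $L$, and innermost circle surgeries make $D$ disjoint from it. So we may assume that $D$ misses $\widehat P\times[1,2]$.

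Choose such a disc $D$ to meet the annuli $\partial\widehat P\times[0,1]$ minimally. A circle of intersection cannot be essential in these annuli, since it would give a $V_1$-curve parallel to $\partial\widehat P$, and this curve could be pushed off $\widehat P$. Inessential circles are removed by surgery. Every arc of intersection has both ends on $H$, so surgery along an outermost arc would give a compressing disc with fewer intersections. Hence $D$ misses the annuli.

If $\partial D\subset\widehat P$, then $D\subset\widehat P\times[0,1]$ and $\partial D$ is inessential. Otherwise $\partial D$ is a $V_1$-curve that misses $\widehat P$. Both cases are impossible, and the side $V_2$ is symmetric.

Now let $L'$ be a minimal union of components of $L$ in whose complement $H$ is incompressible. If $X$ were reducible, it would contain an essential sphere disjoint from $H$. This sphere would bound a ball in $E$ that misses $H$ and contains a component of $L'$. Any compressing disc can be isotoped off such a ball, so that component could be omitted. This contradicts minimality.
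\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(b)]
Suppose first that $H$ is $\partial$-strongly irreducible. By Theorem~\ref{thm:almost}, we may take it to be almost normal. Apply Proposition~\ref{prop:core} and Lemma~\ref{lem:drill}. Since $L'$ consists of thickened parallel copies of components of $P$, the pair $(E,L')$ is controlled.

Take a meridional band in $\partial E$ that contains $\partial H$, and apply Proposition~\ref{prop:weight} to $H\subset X$. The resulting homeomorphism fixes $\partial L'$, so it extends over $E$. Subdividing along the image of $H$ shows that $(E,H)$ is controlled.

Now suppose that $H$ is not $\partial$-strongly irreducible. Then there are disjoint discs $\Delta_1\subset V_1$ and $\Delta_2\subset V_2$, each of which is a compressing or $\partial$-compressing disc. By Observation~\ref{obs:bdry} and strong irreducibility, both are $\partial$-compressing discs, and the arcs $\alpha_i=\Delta_i\cap H$ meet a common puncture. So at least one puncture meets neither arc.

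Let $S$ be the result of $\partial$-compressing $H$ along both discs. After an isotopy, $H$ agrees with $S$ outside a collar of $\partial E$, and is recovered from $S$ by attaching two strips in this collar.

We claim that $S$ is incompressible. A compressing disc for $S$ may be taken to miss the collar. It is then a compressing disc for $H$ whose boundary misses a neighbourhood of $\alpha_1\cup\alpha_2\cup\partial H$. By Observation~\ref{obs:bdry}, this neighbourhood contains both a $V_1$-curve and a $V_2$-curve. This contradicts strong irreducibility.

One meridian of $\partial H$ persists in $\partial S$, so every curve of $\partial S$ is a meridian or is trivial in $\partial E$. Thus $S$ has at most three components, each of which is a boundary-parallel disc or an incompressible level with at most $m+2$ punctures. By part~(a), $(E,S)$ is controlled.

The two strips are determined by two disjoint arcs in $\partial E$ with endpoints on $\partial S$, and these arcs miss the persistent meridian. Any twisting of the arcs can therefore be undone by spinning the other components of $\partial S$. This leaves a finite, computable list of possibilities for the strips, so $(E,H)$ is controlled.
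\end{proof}

\section{Morse positions}\label{sec:words}

We now apply Theorem~\ref{thm:finite}. The level spheres of a Morse position need not be incompressible or strongly irreducible, even when the position is thin. We therefore replace them by a tree of spheres, and keep track of which words the tree can produce.

\subsection{Sphere trees}

Call a Morse function $f\colon S^3\to\mathbb R$ \textbf{spherical} if its regular level sets are unions of spheres, its critical points miss $K$, and $f|_K$ is Morse with distinct critical values.

\begin{lemma}\label{lem:spherical}
If $f$ is spherical, then $K$ has a Morse position whose word is the word of $f|_K$.
\end{lemma}

\begin{proof}
A critical point of index one joins two different level spheres, since otherwise a torus would appear. These spheres lie in different components of the sublevel set, since $S^3$ has no non-separating sphere. So there is one fewer critical point of index one than of index zero. Similarly, there is one fewer of index two than of index three.

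Choose a generic gradient-like vector field. The descending arcs of the index one points then miss $K$ and end at points of index zero. The symmetric statement holds for index two. A critical value can be lowered by a modification supported near its descending manifold~\cite[Lemma~2.1]{Laudenbach}. So, without changing $f$ near $K$, we can move the points of index zero and one below $K$, and the points of index two and three above $K$.

The sublevel set just below $K$ is now a connected handlebody of Euler characteristic one, and hence a ball. The same holds at the top, and $f$ has no critical points in between. Thus an ambient isotopy carries $K$ to a Morse position with the required word.
\end{proof}

\begin{definitions}
Let $\cS$ be a non-empty union of disjoint, transversely oriented levels. Each frontier component of a complementary region $R$ is \textbf{incoming} or \textbf{outgoing}.
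\begin{itemize}[nosep]
\item We call $R$ a \textbf{cap} if its frontier is a single annulus that is parallel through $R$ into $\partial E$.
\item We call $R$ a \textbf{block} if some level $H$, called \textbf{thick}, splits it into two compression bodies with $\partial_+=H$. Here $\partial_-$ must be the incoming frontier for the \textbf{lower} body, and the outgoing frontier for the \textbf{upper} body.
\end{itemize}
We call $\cS$ a \textbf{sphere tree} if every region is a cap or a block. Its dual graph is then a directed tree whose leaves are the caps. An ordering of the leaves is \textbf{admissible} if each source precedes every sink that it reaches by a directed path. Writing $\cup$ for each source and $\cap$ for each sink gives a word, and we say that $\cS$ \textbf{carries} this word.
\end{definitions}

\begin{lemma}\label{lem:tree}
The knot $K$ has a Morse position with word $w$ if and only if some sphere tree carries $w$. In that case, $w$ is the word of a spherical function for which every thick level, and every level of the tree, lies in a level set.
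\end{lemma}

\begin{proof}
Given a Morse position, take one level sphere between each pair of consecutive critical points. Also take a small sphere around each critical point other than the first and last. Every region is then a cap or a compression body, and such a compression body is a block in which one body is trivial. A directed path from a minimum to a maximum exists only if the minimum is lower, so the order by height is admissible.

Conversely, take an admissible ordering, and give the leaves increasing heights in this order. Every source that reaches a given block is lower than every sink reached from that block. So we can assign heights to the blocks that increase along every edge: place each block slightly above the highest source that reaches it, and perturb.

In each block, put the thick level at the assigned height. Build the lower and upper bodies using critical points of index one and two close to this height. In each cap, put one critical point of $f|_K$ at the assigned height, and one extremum of $f$ just beyond it. These pieces assemble into a spherical function with word $w$, and Lemma~\ref{lem:spherical} applies.
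\end{proof}

\begin{lemma}\label{lem:thin}
If some sphere tree carries $w$, then $w$ is carried by a sphere tree $\cS$ that is incompressible in $E$, and whose thick levels are strongly irreducible in $E$. Every block of $\cS$ has degree at least four. If $w$ has length $\ell$, then $\cS$ has at most $2\ell$ components, and each component and each thick level has at most $\ell$ punctures.
\end{lemma}

\begin{proof}
Among the sphere trees that carry $w$, with their thick levels, minimise $\sum_H 3^{p(H)}$. Here $p(H)$ is the number of punctures of the thick level $H$.

First, no compression body is trivial. Suppose the lower body of a block $R$ is trivial, so that $R$ has a single incoming level $F$. If the region beyond $F$ is a block, absorb $R$ into its upper body. If that region is a cap, then $F$ is an annulus and $R$ is a product, so we may absorb $R$ into the cap. Since $F$ is the only edge into $R$, neither operation creates a directed path between leaves. Both lower the sum. The case of an upper body is symmetric. It follows that every block has degree at least four.

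Next, no thick level $H$ has disjoint compressing discs $D_-$ and $D_+$ in its lower and upper bodies. Suppose it does. Their boundaries are not parallel, since otherwise they would give a sphere with points of $K$ on both sides. So they cut $H$ into three parts, each containing punctures.

Replace $H$ by the following levels, in order from bottom to top:
\begin{itemize}[nosep]
\item two thick levels, obtained by compressing $H$ along $D_-$;
\item three new levels of the tree, obtained by compressing $H$ along both discs; and
\item two thick levels, obtained by compressing $H$ along $D_+$.
\end{itemize}
This is the weak reduction of~\cite{CG,ST}, and it divides the block into four blocks. Contracting the three new edges recovers the old directed tree, so every admissible ordering remains admissible. Each new thick level has at most $p(H)-2$ punctures, so the sum decreases. This is a contradiction.

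By the second fact about compression bodies in Section~\ref{sec:prelims}, the frontier of every block is incompressible in that block. The same is true of caps. An innermost disc argument now shows that $\cS$ is incompressible in $E$. Any compressing disc for a thick level can then be moved into its block without changing its boundary. So the thick levels are strongly irreducible in $E$.

The tree has $\ell$ leaves and no vertices of degree two, so it has at most $2\ell$ edges. Outside the caps, $K$ consists of $\ell$ arcs. Each follows a directed path in the tree, and so crosses each level at most once.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:word}]
Let $w$ have length $\ell$. Reject $w$ unless $n_i>0$ for $0<i<\ell$ and $n_\ell=0$. Every remaining word is realised by a planar unknot: add a new arc on the right for each $\cup$, and join two adjacent arcs for each $\cap$ before the last. Since the unknot can be recognised, we may assume that $K$ is non-trivial.

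Compute the integer $N$ of Theorem~\ref{thm:finite} for $m=2\ell$. Using the homeomorphism algorithm, list all triangulations of $E$ with at most $N$ tetrahedra, together with all their subcomplexes that are unions of disjoint levels. Then proceed as follows.
\begin{enumerate}[(1)]
\item For each listed connected level $H'$, compress $H'$ to one side until no compression to that side remains. Do the same on the other side. These processes terminate, since each compression increases the number of levels and preserves the total number of punctures. The two compression bodies form a block. If its frontier is incompressible in it, record the block, with both choices of which side is incoming.
\item For each listed incompressible union $\cS$, and each choice of transverse orientations, test whether every region is homeomorphic to a cap or to a recorded block. The homeomorphisms must respect the incoming frontier, the outgoing frontier and the annuli in $\partial E$.
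\item For each $\cS$ that passes this test, check whether some admissible ordering of the leaves has word $w$. Accept if this ever happens, and reject otherwise.
\end{enumerate}

If the algorithm accepts, then it has found a sphere tree that carries $w$. By Lemma~\ref{lem:tree}, $K$ has a Morse position with this word.

Conversely, suppose such a position exists, and let $\cS$ be given by Lemmas~\ref{lem:tree} and~\ref{lem:thin}. By Theorem~\ref{thm:finite}(a), the pair $(E,\cS)$ is listed up to homeomorphism. Let $R$ be one of its blocks, with thick level $H$. By Theorem~\ref{thm:finite}(b), the pair $(E,H)$ is homeomorphic to a listed pair $(E,H')$.

It remains to check that step~(1) recovers $R$, whichever compressing discs it chooses. Transport these discs to $H$. The frontier of $R$ is incompressible and $E$ is irreducible, so each successive disc can be isotoped into the appropriate body of $R$. It cuts that body into smaller compression bodies. The process stops exactly when all of these are trivial, which means that the compressed levels are parallel to the frontier of $R$. So the recorded block is homeomorphic to $R$, and the algorithm accepts.
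\end{proof}

\subsection{Application: width and bridge number}

\begin{proof}[Proof of Theorem~\ref{thm:invariants} for width and bridge number]
A diagram of $K$ gives one Morse position, and hence an upper bound for each invariant. Only finitely many words have $\sum_i n_i$, or number of maxima, at most this bound. Test each of them using Theorem~\ref{thm:word}. Once an optimal word is known, enumerate the Morse diagrams of $K$ until that word appears.
\end{proof}

\subsection{Application: trunk}

Infinitely many words have $\max_i n_i\leqslant t$, so the trunk needs one more argument. By Kneser--Haken finiteness~\cite{Matveev}, we can compute an upper bound $h$ for the number of disjoint, pairwise non-parallel, essential surfaces in $E$.

\begin{lemma}\label{lem:trunk}
If $K$ has trunk $t$, then this trunk is realised by a word of length at most $t((t+1)h+1)$.
\end{lemma}

\begin{proof}
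Choose a shortest word that realises the trunk. Take a sphere tree $\cS$ from Lemma~\ref{lem:thin}, and a spherical function $f$ from Lemma~\ref{lem:tree}. Every thick level and every component of $\cS$ has at most $t$ punctures. In particular, every block has degree at most $t$. By Lemma~\ref{lem:spherical}, we cannot modify $f$ so as to reduce the number of critical points on $K$ without increasing $|K\cap f^{-1}(s)|$ for some regular value $s$.

Suppose $F\subset\cS$ is a boundary-parallel annulus. The corresponding sphere bounds a ball that meets $K$ in an unknotted arc. Both ends of this arc leave the height $f(F)$ in the same direction. We can redefine $f$ on the ball so that the arc has a single critical point, very close to this height, and this increases no intersection number. So the ball contains only one leaf, and $F$ is the frontier of a cap. It follows that every edge of the tree between two blocks is an essential level.

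Now suppose $F_1,\ldots,F_q$ are parallel essential components of $\cS$, in order, each with $p$ punctures. The region between $F_1$ and $F_q$ is a copy of $S^2\times I$ that meets $K$ in $p$ vertical arcs. It contains at least $2(q-1)$ leaves, since every block has degree at least four.

After a perturbation and possibly relabelling, we have $a=f(F_1)<f(F_q)=b$. Let $g\colon I\to\mathbb R$ run from $a$ to $b$, and be increasing except as follows. If $f$ decreases as we leave $F_1$, then $g$ begins with a small dip below $a$. If $f$ decreases as we arrive at $F_q$, then $g$ ends with a small overshoot above $b$. On each of the $p$ arcs, $f$ takes every regular value at least as often as $g$ does.

Replace $f$ on $S^2\times I$ by $g$ composed with the projection. Near each turning point of $g$, add a small multiple of a height function on $S^2$. The result is spherical, increases no intersection number, and has at most $2p$ critical points on these arcs. By minimality, $2(q-1)\leqslant2p$, so $q\leqslant t+1$.

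Thus at most $(t+1)h$ edges join two blocks, and there are at most $(t+1)h+1$ blocks. Each is adjacent to at most $t$ leaves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariants} for trunk]
The unknot has trunk two. For a non-trivial knot, a diagram gives an upper bound for $t$. Lemma~\ref{lem:trunk} then leaves finitely many words, and we test each of them using Theorem~\ref{thm:word}. An optimal position is found by enumeration, as before.
\end{proof}

\end{document}
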